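\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\cc{\mathbb C}
\newcommand\rr{\mathbb R}
\newcommand\bb{\mathbb B}
\newcommand\br{\mathbf R}
\newcommand\sV{\mathcal V}
\newcommand\sR{\mathcal R}
\newcommand\sE{\mathcal E}
\newcommand\sA{\mathcal A}
\newcommand\sO{\mathcal O}
\newcommand\fm{\mathfrak m}
\newcommand\git{/\!\!/}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\re}{Re}

\title[A global exponential map for cohomology jump loci]{A global exponential map for the cohomology jump loci of compact K\"ahler manifolds}
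\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Near a semisimple representation, the representation variety of a compact K\"ahler manifold is a quadratic cone and the cohomology jump loci are resonance varieties. We show that, in every rank, this local isomorphism can be chosen so that it extends holomorphically to the whole cone. The extension pulls back each jump locus, with its scheme structure, exactly to the corresponding resonance variety, and its image is Zariski open. Along the way we prove that the strata of the character variety on which the cohomology is constant are Oka manifolds, and that so is every complex manifold which is dominable at each of its points.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold, and let $\br=\br(X,n)$ be the affine scheme of homomorphisms from $\pi_1(X)$ to $G=GL(n,\cc)$. Write $L_\rho$ for the local system with monodromy $\rho$. The cohomology jump loci
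$$\sV^i_r=\{\rho\in\br \mid \dim H^i(X,L_\rho)\geq r\}$$
are the closed subschemes defined by the determinantal ideals of the universal cochain complex. For $n=1$ their components are translated subtori \cite{GL}, \cite{A}. Each component is therefore the image of a linear space under an entire map, the exponential.

In higher rank the known counterpart of this statement is local. Let $\rho$ be semisimple. The tangent space of $\br$ at $\rho$ is the space $Z^1$ of cocycles with values in the adjoint representation, and a cocycle $\eta$ has a class $\bar\eta\in H^1(X,\End L_\rho)$. The equation $\bar\eta\wedge\bar\eta=0$ defines a quadratic cone $C\subset Z^1$. It contains the resonance varieties
$$\sR^i_r=\{\eta\in C\mid \dim H^i(H^\bullet(X,L_\rho),\bar\eta\wedge)\geq r\},$$
whose scheme structure comes from the determinantal ideals of the universal Aomoto complex. Goldman and Millson \cite{GM1} and Simpson \cite{S1} proved that the germs $(\br,\rho)$ and $(C,0)$ are isomorphic. Extending work of Dimca and Papadima \cite{DP}, Wang \cite{W} showed that this isomorphism matches the reduced germs of $\sV^i_r$ and $\sR^i_r$. Budur and Wang \cite{BW} showed that it also matches the scheme structures.

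Other work has put mixed Hodge and twistor structures on these germs and has treated non-compact manifolds; see \cite{ES}, \cite{Le}, \cite{CDHP} and the survey \cite{Ba}. Much less is known about the global geometry of the jump loci in higher rank; see the discussion in \cite{Lr}, and \cite{T} for rank two. Our purpose is to remove the word ``germ'' from the theorem of Wang and Budur--Wang.

Let $M$ be the reduced character variety and $p\colon\br\to M$ the quotient map on points. The points of $M$ are the semisimple local systems $L$ of rank $n$. A \emph{stratum} is a connected component of a subset of $M$ obtained by fixing all the numbers $\dim H^i(X,L)$ and $\dim H^i(X,\End L)$.

\begin{theorem}\label{main}
For every semisimple $\rho\in\br$ there is a holomorphic map of complex spaces
$$\Exp\colon C\longrightarrow \br,$$
defined on the whole cone, with the following properties.
\begin{enumerate}
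\item $\Exp$ induces an isomorphism of germs $(C,0)\to(\br,\rho)$ whose differential is the identity.
\item $\Exp^{-1}(\sV^i_r)=\sR^i_r$ for all $i$ and $r$, as possibly non-reduced complex subspaces of $C$.
\item The image of $\Exp$ is the Zariski open set $p^{-1}(U_\rho)$, where $U_\rho$ is the union of the strata whose closure contains $p(\rho)$.
\end{enumerate}
\end{theorem}

In particular, the Aomoto complex of $\eta$ computes the Betti numbers of $L_{\Exp(\eta)}$ for every $\eta\in C$, however large. Even in rank one the usual exponential does not have this property, because of its periods.

\begin{cor}\label{cover}
There are finitely many semisimple representations, with quadratic cones $C_1,\dots,C_k$, and a surjective holomorphic map $C_1\sqcup\dots\sqcup C_k\to\br$ under which each $\sV^i_r$ pulls back to the disjoint union of the corresponding resonance varieties.
\end{cor}

The proof uses Oka theory. A complex manifold $Y$ is \emph{Oka} if every holomorphic map to $Y$ from a neighborhood of a compact convex set $K\subset\cc^b$ is a uniform limit on $K$ of entire maps $\cc^b\to Y$; see \cite{F1}. It is \emph{dominable} at $y$ if some entire map to $Y$ sends $0$ to $y$ and is a submersion at $0$.

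\begin{theorem}\label{strata}
There are finitely many strata. Each is a smooth locally closed subvariety of $M$ and an Oka manifold.
\end{theorem}

\begin{theorem}\label{oka}
A complex manifold which is dominable at every point is an Oka manifold.
\end{theorem}

The converse of Theorem \ref{oka} is standard, and the two conditions are compared in \cite{FL}. For maps from Riemann surfaces, the corresponding approximation theorem is due to Alarc\'on and Forstneri\v c \cite{AF}. We do not know a reference for the general case.

Section 2 contains the complex analysis. It combines the gluing of sprays, due to Gromov and Forstneri\v c, with the shape of the basin of a H\'enon type automorphism. In Section 3 we apply this to the twistor lines of Hitchin, Deligne and Simpson \cite{S3} and prove Theorem \ref{strata}. In Section 4 we construct $\Exp$ by solving a differential equation along the rays of the cone, correcting its coefficients one subcone at a time so that the solutions do not escape. Working stratum by stratum on a categorical quotient and lifting vector fields from it are ideas from equivariant Oka theory \cite{KLS1}, \cite{KLS2}. The last section gives an application to K\"ahler groups and discusses the limits of Theorem \ref{main}.

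Throughout, $\br$, $C$ and the loci in them keep their possibly non-reduced structures. Rectangles in $\cc$ are closed and have sides parallel to the axes, and a box is a product of rectangles.

\section{Dominable manifolds and the Oka property}

We write the points of $\cc^{1+m}$ as $z=(t,w)$. In the next lemma we use the maximum norm.

\begin{lemma}\label{henon}
For each $m\geq1$ there are an integer $a\geq 2$, pseudoconvex open sets $W_1\supset W_2\supset\cdots$ in $\cc^{1+m}$, and an open set $\Omega\cong\cc^{1+m}$ with $0\in\Omega\subset\bigcap W_j$, such that
\begin{enumerate}
\item $|w|<\max(3,|t|)$ on $W_1$;
\item if $(t,w)\in W_{j+1}$, then the ball of radius $e^{-aj}(1+|t|)^{-a}$ about $(t,w)$ lies in $W_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the shift-like automorphism (cf.\ \cite{BP})
$$\mathsf H(t,w_1,\dots,w_m)=\bigl(\tfrac12w_m,\ w_1^2+\tfrac12t,\ w_2^2+\tfrac12w_1,\ \dots,\ w_m^2+\tfrac12w_{m-1}\bigr).$$
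The origin is an attracting fixed point, so its basin $\Omega$ is biholomorphic to $\cc^{1+m}$ \cite[Appendix]{RR}. Put $z_j=\mathsf H^j(z)$ and $\ell_j=\log\max(3,|z_j|)$. Since $\ell_{j+1}\leq2\ell_j+1$, the functions $2^{-j}(\ell_j+1)$ of $z$ decrease to a plurisubharmonic function $g\geq0$, which vanishes on $\Omega$. Set $W_j=\{g<16^{-j}\}$.

The set $E=\{|w|\geq\max(3,|t|)\}$ is mapped into itself, and $\ell_{j+1}\geq2\ell_j-1$ when $z_j\in E$. Hence $\ell_j\leq2^jg(z)+1$ when $z_j\in E$. In particular $g\geq\log3-1>1/16$ on $E$, which proves (1). If $\mathsf H(z)=(t',w')\notin E$, then $|w'|<\max(3,|w|/2)$. It follows that $|w|^2\leq|w'|+|z|/2\leq2\max(3,|z|)$, and so $\ell_1\leq\max(\log3,\ell_0/2)$. Combining the two cases, we get for all $z$ and $j$
\begin{equation}\label{orbit}
\ell_j\leq2^{-j}\ell_0+2^jg(z)+2.
\end{equation}

Suppose that $g(z)<2^{-k}$. Choose $i\geq1$ with $2^{i-1}\leq\ell_0<2^i$, and put $l=k+i$. By \eqref{orbit}, $\sum_{j<l}\ell_j\leq6\ell_0+2k$ and $\ell_l\leq2^i+3$. On the unit ball about $z_j$ the map $\mathsf H$ has Lipschitz constant at most $3e^{\ell_j}$. So $|z'-z|\leq e^{-4k-8\ell_0}$ implies $|z'_j-z_j|\leq1$ for all $j\leq l$, and then
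$$g(z')\leq2^{-l}(\ell_l+2)<2^{2-k}.$$
Taking $k=4(j+1)$ and using (1), we obtain (2) for a large $a$.
\end{proof}

The next proposition will be applied to two charts along a twistor line.

\begin{prop}\label{dominable}
Let $Y$ be a complex manifold of dimension $m$, and let $\beta\subset\cc^m$ be a ball about $0$. Let $\chi_\pm\colon\cc^*\times\beta\to Y$ be holomorphic maps such that, for all $\lambda\in\cc^*$,
$$\chi_+(\lambda,0)=\chi_-(\lambda,0),\qquad \partial_v\chi_+(\lambda,0)=\lambda\,\partial_v\chi_-(\lambda,0),$$
and these derivatives are invertible. Then $Y$ is dominable at $\chi_\pm(1,0)$.
\end{prop}

\begin{proof}
We may assume $m\geq1$. Put $s_\pm(t,v)=\chi_\pm(e^t,e^{\mp t/2}v)$. For some $\epsilon_0>0$, the map $s_\pm$ is defined when $\pm\re t\geq-2$ and $|v|\leq\epsilon_0e^{|\re t|/2}$. The two maps are $4\pi i$-periodic in $t$ and agree to first order along $v=0$. So for $|\re t|\leq2$ and $v$ in a fixed small ball,
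$$s_-(t,v)=s_+(t,v+\gamma(t,v)),\qquad\gamma(t,0)=0,\qquad|\partial_v\gamma|\leq c|v|.$$
Here and below, $c$ denotes constants independent of the parameters $\epsilon$ and $j$ introduced next.

With the notation of Lemma \ref{henon}, let $k=a(m+1)+4$ and
$$\phi(t)=\Bigl(\frac{\sinh(t/2k)}{t/2k}\Bigr)^k,\qquad \mu(t)=(1+|t|)^{-k}e^{|\re t|/2}.$$
The function $|\phi(t)|^2+|\phi(t+\pi ik)|^2$ is bounded above and below by positive multiples of $\mu^2$, and its logarithm is subharmonic. Write $\|u\|$ for the $L^2$ norm of $u/\mu$ on the domain of $u$. Put
$$W_j^\pm=W_j\cap\{\pm\re t>-1-2^{-j}\},\qquad\Sigma_j=W_j^+\cap W_j^-.$$

We claim that every holomorphic $r$ on $\Sigma_j$ with $\|r\|<\infty$ can be written as $r=u^+-u^-$, where $u^\pm$ is holomorphic on $W_j^\pm$ and
\begin{equation}\label{split}
\|(1+|t|)^{-2}u^\pm\|\leq c\|r\|,\qquad |u^\pm|\leq c^j\|r\|\,(1+|t|)^{-2}e^{|\re t|/2}\ \text{ on }W_{j+1}^\pm.
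\end{equation}
Fix a smooth function $\kappa$ of $\re t$ which is $0$ for $\re t\leq-1$ and $1$ for $\re t\geq1$. By H\"ormander's theorem \cite[Theorem 4.4.2]{H} and Lemma \ref{henon}(1), the equation $\bar\partial u=r\,\bar\partial\kappa$ has a solution on $W_j$ with $\|(1+|t|)^{-2}u\|\leq c\|r\|$. Take $u^+=u+(1-\kappa)r$ and $u^-=u-\kappa r$. This gives the first estimate. The second follows from the mean value inequality on the balls of Lemma \ref{henon}(2) and the choice of $k$.

For small $\epsilon>0$ we now define holomorphic maps $v_j^\pm\colon W_j^\pm\to\cc^m$. Start with $v_1^\pm=\epsilon\phi(t)w$. Given $v^\pm_j$, split
$$r_j=\gamma(t,v_j^-)-v_j^++v_j^-$$
as $u_j^+-u_j^-$, and put $v_{j+1}^\pm=v_j^\pm+u_j^\pm$. Then $\|r_1\|\leq c\epsilon^2$ and $r_{j+1}=\gamma(t,v_{j+1}^-)-\gamma(t,v_j^-)$. As long as
\begin{equation}\label{close}
|v_l^\pm-v_1^\pm|\leq\epsilon(1+|t|)^{-2}e^{|\re t|/2}\qquad(l\leq j+1),
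\end{equation}
we have $|r_{j+1}|\leq c\epsilon(1+|t|)^{-2}|u_j^-|$ on $\Sigma_{j+1}$, and hence $\|r_{j+1}\|\leq c\epsilon\|r_j\|$. For small $\epsilon$ the sum $\sum c^j\|r_j\|$ is then $O(\epsilon^2)$. So \eqref{split} gives \eqref{close} for all $l$ by induction, with $O(\epsilon^2)$ in place of $\epsilon$.

The limits $v^\pm$ are holomorphic on $\Omega\cap\{\pm\re t>-1\}$ and bounded by $c\epsilon e^{|\re t|/2}$. On the overlap they satisfy $v^+=v^-+\gamma(t,v^-)$. Thus the maps $s_\pm(t,v^\pm)$ glue to a holomorphic map $\Omega\to Y$. On a fixed small ball we have $v^-(0,w)=\epsilon w+O(\epsilon^2)$, so this function has a nondegenerate zero. At that point our map is a submersion with value $\chi_-(1,0)$.
\end{proof}

We turn to Theorem \ref{oka}. Let $f$ be a holomorphic map from a neighborhood of a compact convex set $K\subset\cc^b$ to a manifold $Y$ of dimension $d$. A \emph{spray} over $f$ is a holomorphic map $s(z,v)$, defined near $K\times0\subset\cc^{b+d}$, such that $s(z,0)=f(z)$ and $\partial_vs$ is invertible. Sprays exist, because the graph of $f$ has a Stein neighborhood and $f^*TY$ is trivial near $K$. We recall the usual gluing lemma, cf.\ \cite[Chapter 5]{F1}.

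\begin{lemma}\label{glue}
Let $D\subset\cc^b$ be a bounded, smooth, strongly convex domain. Let $\zeta$ be holomorphic near $\overline D$, let $\delta>0$, and put $D^\pm=D\cap\{\pm\re\zeta>-\delta\}$. Let $\beta\subset\cc^d$ be a ball about $0$, and let $s$ be a map to $Y$, holomorphic near $\overline{D^+\cap D^-}\times\overline\beta$, with $\partial_vs$ invertible. If holomorphic maps $s^\pm\colon D^\pm\times\beta\to Y$ are close enough to $s$ on $(D^+\cap D^-)\times\beta$, then there are holomorphic maps $v^\pm\colon D^\pm\to\beta$, as small as we please, such that $s^+(z,v^+(z))=s^-(z,v^-(z))$ on $D^+\cap D^-$.
\end{lemma}

\begin{proof}
For $v$ in a smaller ball we have $s^-(z,v)=s^+(z,v+\gamma(z,v))$, with $\gamma$ and $\partial_v\gamma$ uniformly small. A cutoff function and the sup norm estimate for $\bar\partial$ on $D$ give bounded linear operators $T^\pm\colon H^\infty(D^+\cap D^-)\to H^\infty(D^\pm)$ with $T^+r-T^-r=r$. Solve $r=\gamma(z,T^-r)$ by the contraction principle, and put $v^\pm=T^\pm r$.
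\end{proof}

\begin{defn}
The map $f$ is \emph{extendable} on $K$ if $K$ has a bounded neighborhood $V$ such that, for every ball $\bb\supset V$, the map $f$ is a uniform limit on $V$ of holomorphic maps $\bb\to Y$. It is \emph{good} on $K$ if, for every $l\geq 0$, every holomorphic map $f'$ defined near $K\times0\subset\cc^{b+l}$ with $f'(z,0)=f(z)$ is extendable on $K\times0$. The set $K$ is \emph{admissible} if every holomorphic map from a neighborhood of $K$ to an everywhere dominable manifold is good on $K$.
\end{defn}

For $f$ to be good, it suffices that one spray $s$ over $f$ be extendable. Indeed, we can write $f'(z,y)=s(z,v(z,y))$ and approximate $v$ by polynomials. Consequently, a map which is good on $K$ is good on all compact convex subsets of some neighborhood of $K$. Admissibility is preserved by complex affine embeddings. A point is admissible, since a germ of a map to an everywhere dominable manifold lifts through an entire map, and the lift can be approximated by polynomials.

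\begin{lemma}\label{cut}
Let $K\subset\cc\times\cc^m$ be a compact convex set whose nonempty fibers $K_t\subset\cc^m$ are admissible. Assume that $K$ is the product of a rectangle and a convex set, or that $K\subset\rr\times\cc^m$. Then $K$ is admissible.
\end{lemma}

\begin{proof}
Let $f$ map a neighborhood of $K$ to an everywhere dominable manifold $Y$. It is good on each fiber, hence on the part of $K$ over any sufficiently small rectangle or interval. We reassemble $K$ from such parts, two at a time. After translating, and replacing $t$ by $it$ if necessary, it is enough to prove the following: if $0\in K$ and $f$ is good on both sets $K^\pm=K\cap\{\pm\re t\geq0\}$, then $f$ is good on $K$. Replacing $f$ by a spray and $K$ by $K\times0$, we need only show that $f$ is extendable on $K$.

We first fix the neighborhood $V$. Choose a spray $s$ over $f$, open neighborhoods $V^\pm$ of $K^\pm$, and a ball $\beta$, such that $s$ can be approximated on each of $V^\pm\times\overline\beta$ by maps defined on arbitrarily large balls. By the assumption on the shape of $K$, there are a rectangle $\Pi$ whose interior contains the projection of $K$, and a bounded convex open neighborhood $U$ of the fiber $K_0$, such that
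$$\Sigma=(\Pi\cap i\rr)\times\overline U\subset V^+\cap V^-.$$
Let $Y'$ be the union of all open subsets of
$$\{(\tau,\omega)\in\cc\times\cc^m\mid\omega\in U\text{ or }|\tau|>1\}$$
which are biholomorphic to $\cc^{1+m}$. It is everywhere dominable. It contains $0\times U$: for $w_0\in U$ and small $\epsilon$, it contains the image of $\Omega$ under $(t,w)\mapsto(t,w_0+\epsilon w)$, by Lemma \ref{henon}(1). Since $K_0$ is admissible, the map $w\mapsto(0,w)\in Y'$ is extendable on $K_0$. Let $V'$ be a convex open neighborhood of $K_0$ as in the definition of extendability.

Choose $A\geq0$ such that $e^{-At^2}w\in V'$ for all $(t,w)\in K$. In the product case we take $A=0$, and in the real case any large $A$ will do. Let $V$ be a neighborhood of $K$ so small that on $\overline V$ we have $t\in\operatorname{int}\Pi$ and $e^{-At^2}w\in V'$, and that $\overline V\cap\{\pm\re t\geq0\}\subset V^\pm$.

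Now let a ball $\bb\supset V$ be given. Choose $R$ with $|t|<R$ on $\overline\bb$ and on $\Pi$. Take a close approximation to $w\mapsto(0,w)$ with values in $Y'$, defined on a very large ball. Multiply its first component by $2R$, and evaluate it at $e^{-At^2}w$. This gives holomorphic maps $\tau,\omega$ near $\overline\bb$, as close as we like to $0$ and $e^{-At^2}w$ on $V$, such that $\omega\in U$ wherever $|\tau|\leq2R$. Put $\zeta=t+\tau$. Then $\omega\in U$ wherever $|\zeta|\leq R$.

Let $J\subset i\rr$ be a compact segment containing $0$ and $\zeta(\overline\bb)\cap i\rr$. Consider two continuous functions on $\Pi\cup J$. The first is the nearest point retraction to $\Pi$. The second takes values in $[0,1]$, equals $1$ on $\Pi$, and vanishes at the points of modulus at least $R$. By Mergelyan's theorem we can approximate them by polynomials $\phi_0$ and $\phi_1$. Define
$$\psi=\bigl(\phi_0(\zeta),\ \phi_1(\zeta)\,e^{A\zeta^2}\omega\bigr)\colon\overline\bb\to\cc^{1+m}.$$
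On $V$, the map $\psi$ is close to the identity and $\zeta$ is close to $t$. So $\psi$ maps $V\cap\{\pm\re\zeta\geq0\}$ into $V^\pm$. Where $\re\zeta=0$ we have $0<e^{A\zeta^2}\leq1$, and either $\omega\in U$ or $\phi_1(\zeta)$ is close to $0$. Since $U$ is convex and contains $0$, the values of $\psi$ there are close to $\Sigma$. By compactness, $\psi$ maps $\overline\bb\cap\{|\re\zeta|\leq\delta\}$ into $V^+\cap V^-$ for some $\delta>0$.

Finally, approximate $s$ on $V^\pm\times\overline\beta$ by maps $s^\pm$ defined on a ball containing $\psi(\overline\bb)\times\overline\beta$. Lemma \ref{glue}, applied on $\bb$ to the maps $s^\pm(\psi(z),v)$, gives a holomorphic map $\bb\to Y$ close to $f$ on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oka}]
By Lemma \ref{cut}, the product of an admissible set and a box is admissible. In particular boxes are admissible. We show by induction on $b$ that every compact convex set $K\subset\cc^b$ is admissible. By the induction hypothesis and the real case of Lemma \ref{cut}, this holds for the sets contained in a real hyperplane.

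Let $f$ be holomorphic near $K\times0\subset\cc^{b+l}$. Choose a convex polytope $P$ and a box $V$ such that $P\times V$ is a neighborhood of $K\times0$ and $f$ is holomorphic near $P\times V$. There is a chain $P=P_k\subset\dots\subset P_0$ in which $P_0$ is a box and $P_j=P_{j-1}\cap\{\re\zeta_j\leq0\}$, with $\zeta_j$ complex affine.

Suppose we have a map holomorphic near $P_j\times V$, and let $s$ be a spray over it. The face $(P_{j-1}\cap\{\re\zeta_j=0\})\times V$ is admissible. So on a fixed neighborhood of this face, and for $v$ in a fixed ball, we can approximate $s$ by maps $s^+$ defined on a large ball. Apply Lemma \ref{glue} with $s^-=s$, with a small $\delta$, and with $D$ a thin strongly convex neighborhood of $P_{j-1}\times V$. We obtain a map holomorphic near $P_{j-1}\times V$ which approximates the given one on $P_j\times V$. After $k$ steps we reach the box $P_0\times V$, which is admissible. Hence $f$ is a limit on $P\times V$ of maps defined on arbitrarily large balls, and $K$ is admissible.

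Applying this to an increasing sequence of balls, with errors summable in a complete metric on $Y$, gives approximation by entire maps.
\end{proof}

We will use the Oka property through the following case of Forstneri\v c's Oka principle for sections of branched maps, applied to the projection $Q\times T\to Q$. See \cite[Theorem 6.14.6]{F1}, which extends \cite[Theorem 2.1]{F2}.

\begin{theorem}[Forstneri\v c]\label{forst}
Let $Q$ and $T$ be reduced irreducible affine varieties, $Q'\subsetneq Q$ a closed subvariety, and $S\subset T$ a smooth Zariski open subset which is an Oka manifold. Let $K\subset Q$ be compact and holomorphically convex. Let $\phi\colon Q\to T$ be continuous, holomorphic near $Q'\cup K$, and such that $\phi(Q\setminus Q')\subset S$. Then there is a holomorphic map $\Phi\colon Q\to T$ with $\Phi(Q\setminus Q')\subset S$ which approximates $\phi$ on $K$ and agrees with $\phi$ to any prescribed finite order along $Q'$.
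\end{theorem}

\begin{rmk}\label{onto}
If $\dim Q=\dim S$, one can also arrange that $\Phi(Q\setminus Q')=S$, by the argument of \cite{F3}. Cover $S$ by compact sets $L_1,L_2,\dots$, each contained in a coordinate ball. At the $j$th step, choose a large holomorphically convex compact set $K_j$, and a small closed ball $\beta_j$ in the smooth part of $Q\setminus(Q'\cup K_j)$ such that $K_j\cup\beta_j$ is holomorphically convex. Since $S$ is connected, we can change the current map continuously near $\beta_j$ so that it maps $\beta_j$ biholomorphically onto a neighborhood of $L_j$. Then apply Theorem \ref{forst} with $K_j\cup\beta_j$. If the $K_j$ exhaust $Q$, contain the earlier balls, and the approximations are close enough, the limit has all the required properties.
\end{rmk}

\section{Twistor lines in the strata of the character variety}

Fix a semisimple representation $\rho$. Let $H\subset G$ be its centralizer, and let $\fm$ be an $H$-stable complement to the Lie algebra of $H$ in $\mathfrak{gl}(n,\cc)$. Let $\bar C\subset H^1(X,\End L_\rho)$ be the cone $\eta\wedge\eta=0$, so that $C\cong\fm\times\bar C$. From now on, \emph{jump ideals} and \emph{resonance ideals} refer to the cohomology of both $L$ and $\End L$.

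\begin{defn}
A \emph{slice} at $\rho$ is an $H$-equivariant holomorphic germ $f\colon(\bar C,0)\to(\br,\rho)$ which pulls back the jump ideals to the resonance ideals, and for which
\begin{equation}\label{chart}
(\fm\times\bar C,0)\to(\br,\rho),\qquad(v,\eta)\mapsto e^vf(\eta)e^{-v},
\end{equation}
is an isomorphism.
\end{defn}

We review the construction of a slice, keeping track of the twistor parameter. Give the flat bundle $(E,D)$ of $\rho$ a harmonic metric \cite{C}. As in \cite[Sections 1--2]{S1}, write $D=D'+D''$ with $D'=\partial+\bar\theta$ and $D''=\bar\partial+\theta$. These are anticommuting differentials on the forms with values in $E$ or in $\End E$. By the K\"ahler identities they have the same Laplacian, and each anticommutes with the adjoint of the other. We identify cohomology with harmonic forms. Let $\mathsf P$ be the harmonic projection, $\mathsf G$ the Green operator, and $\mathsf h=(D'')^*\mathsf G$. Then $\mathsf h$ takes $D'$-closed forms to $D'$-exact forms, and
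\begin{equation}\label{homotopy}
(D''+\lambda D')\,\mathsf h+\mathsf h\,(D''+\lambda D')=1-\mathsf P\qquad\text{for all }\lambda\in\cc.
\end{equation}
For a small harmonic $1$-form $\eta$ with values in $\End E$, Kuranishi's equation $\omega=\eta-\mathsf h(\omega\wedge\omega)$ has a unique small solution $\omega$. It is smooth and depends holomorphically on $\eta$. Exchanging $D'$ and $D''$ gives a second form $\omega'$. For $\lambda\in\cc^*$ put
$$\nabla_\lambda=\partial+\bar\partial+\lambda^{-1}\theta+\lambda\bar\theta,$$
$$\nabla^-_{\lambda,\eta}=\nabla_\lambda+\lambda^{-1}\omega^{1,0}+\omega^{0,1},\qquad
\nabla^+_{\lambda,\eta}=\nabla_\lambda+(\omega')^{1,0}+\lambda(\omega')^{0,1}.$$

\begin{lemma}\label{family}
There is $\epsilon>0$ such that the connections $\nabla^\pm_{\lambda,\eta}$ are flat for all $\lambda\in\cc^*$ and all $\eta\in\bar C$ with $|\eta|<\epsilon$. Their de Rham complexes on $E$ and on $\End E$ are homotopy equivalent to the corresponding Aomoto complexes of $\eta$.
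\end{lemma}

\begin{proof}
By symmetry we treat $\nabla^-$. Let $\omega_k$ be the part of $\omega$ of degree $k$ in $\eta$. Thus $\omega_1=\eta$, and $\omega_k=-\mathsf h\sigma_k$ for $k\geq2$, where $\sigma_k=\sum_{i+j=k}\omega_i\wedge\omega_j$. We claim that on $\bar C$, for $k\geq2$, the form $\omega_k$ is $D'$-exact and $D''\omega_k=-\sigma_k$. By induction, $\sigma_k$ is killed by $D'$ and by $D''$. Moreover $\mathsf P\sigma_k=0$: for $k=2$ this is the equation of $\bar C$, and for $k>2$ the form $\sigma_k$ is $D'$-exact. The claim follows from \eqref{homotopy}. Hence $(D''+\lambda D'+\omega)^2=0$. Multiplying the forms of type $(i,j)$ by $\lambda^{-i}$ turns this operator into $\nabla^-_{\lambda,\eta}$.

Choose $\epsilon$ so that the operator $\mathsf h\omega$ has norm less than $1$. This condition does not involve $\lambda$. By \eqref{homotopy} and the homological perturbation lemma, the complex with differential $D''+\lambda D'+\omega$ is homotopy equivalent to the space of harmonic forms with differential $\sum_{k\geq0}\mathsf P\omega(-\mathsf h\omega)^k$. For harmonic $\alpha$, the forms $(\omega-\eta)\alpha$ and $\omega(\mathsf h\omega)^k\alpha$ with $k\geq1$ are $D'$-exact. So this differential is $\alpha\mapsto\mathsf P(\eta\alpha)$.
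\end{proof}

Let $\chi_\pm(\lambda,\eta)\in\br$ be the monodromy of $\nabla^\pm_{\lambda,\eta}$. It depends holomorphically on $(\lambda,\eta)$. The local theorem quoted in the introduction takes the following form.

\begin{theorem}[Goldman--Millson, Simpson, Wang, Budur--Wang]\label{local}
The germ $f=\chi_-(1,\cdot)$ is a slice.
\end{theorem}

Indeed, $\omega$ is the Kuranishi family of $\rho$, and \eqref{chart} is the isomorphism of \cite{GM1}, \cite{GM2}, \cite{S1}; see \cite{ES} and \cite{CDHP} for this explicit form. It is equivariant because $H$ commutes with all the operators used. The assertion about ideals is that of \cite{BW}. For this particular $f$, it follows by running the proof of Lemma \ref{family} over the Artinian quotients of $\sO_{\bar C,0}$.

We also need two standard consequences of Luna's slice theorem and of Kempf--Ness theory; see \cite{Lu}, \cite{N} and \cite[Section 10]{S2}.
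\begin{enumerate}
\item[(L1)] A slice induces an isomorphism of germs $(\bar C\git H,0)\to(\br\git G,p(\rho))$. In particular, a tangent vector at $\rho$ whose class in $H^1(X,\End L_\rho)$ is nonzero and $H$-invariant has nonzero image in $\br\git G$.
\item[(L2)] If $p(\rho')$ is close to $p(\rho)$, then some conjugate of $\rho'$ is close to $\rho$.
\end{enumerate}

Let $N\subset H^1(X,\End L_\rho)$ be the linear subspace of the classes which act by zero on $H^\bullet(X,L_\rho)$ and on $H^\bullet(X,\End L_\rho)$. The action on $H^1(X,\End L_\rho)$ shows that $N\subset\bar C$. The action on $H^0(X,\End L_\rho)$ shows that $H$ fixes $N$ pointwise.

\begin{lemma}\label{semisimple}
After decreasing $\epsilon$, the representations $\chi_\pm(\lambda,\eta)$ are semisimple for all $\lambda\in\cc^*$ and all $\eta\in N$ with $|\eta|<\epsilon$.
\end{lemma}

\begin{proof}
Again we treat $\chi_-$. The form $\omega$ commutes with $H$, so it preserves the irreducible summands of $(E,D)$. It suffices to show that each summand stays irreducible, and we may assume that $(E,D)$ is irreducible.

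Suppose that $\nabla^-_{\lambda,\eta}$ preserves a subbundle $0\neq F\neq E$. Then $F$ is flat, so it has degree zero. Let $b'$, $b''$ and $b_\mu$ be the components from $F$ to $F^\perp$ of $D'$, $D''$ and $\nabla_\mu$, where $\mu\in\cc^*$. Thus
$$b_\mu=\mu^{-1}(b''+\mu b')^{1,0}+(b''+\mu b')^{0,1}.$$
The metric adjoint of the flat connection $\nabla_\mu$ is $\nabla_{-1/\bar\mu}$. So the connection induced by $\nabla_\mu$ on $F$ has curvature $b_{-1/\bar\mu}^*\wedge b_\mu$. Integrating its trace against the appropriate power of the K\"ahler form gives
$$\langle b''+\mu b',\ b''-\bar\mu^{-1}b'\rangle_{L^2}=0\qquad\text{for all }\mu\in\cc^*.$$
Hence $b'$ and $b''$ are orthogonal and have the same norm. Since $F$ is preserved by $D''+\lambda D'+\omega$, we have $\|b''+\lambda b'\|\leq\|\omega\|$. Therefore $\|b'\|=\|b''\|\leq\|\omega\|$, whatever the value of $\lambda$.

The orthogonal projection $\Pi_F$ onto $F$ thus satisfies $\|D\Pi_F\|=O(\|\omega\|)$. The flat endomorphisms of $E$ are scalar, so the Poincar\'e inequality shows that the trace-free part of $\Pi_F$ has $L^2$ norm $O(\|\omega\|)$. But its pointwise norm is at least $1/\sqrt2$. This is a contradiction for small $\epsilon$.
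\end{proof}

\begin{proof}[Proof of Theorem \ref{strata}]
Let $f$ be the slice of Theorem \ref{local}. By (L2), a semisimple representation whose class is close to $p(\rho)$ is conjugate to $f(\eta)$ for a small $\eta$. By Lemma \ref{family}, it has the same Betti numbers as $\rho$, for $L$ and for $\End L$, if and only if $\eta\in N$. Conversely, $f(\eta)$ is semisimple for small $\eta\in N$, by Lemma \ref{semisimple}. By (L1), the map $p\circ f$ embeds the germ $(N,0)$ into $M$. So each level set of the Betti numbers in $M$ is a complex submanifold. These sets are finite in number, and they are constructible because the semisimple representations form a constructible subset of $\br$. This proves the assertions other than the Oka property.

Let $S$ be the stratum of $p(\rho)$, and let $\beta$ be the $\epsilon$-ball in $N$. By Lemmas \ref{family} and \ref{semisimple}, the maps $p\circ\chi_\pm$ send $\cc^*\times\beta$ into $S$. They agree along $\eta=0$. The derivatives of $\chi_-$ and $\chi_+$ at $(\lambda,0)$ in a direction $\eta\neq0$ are represented by the forms
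$$\lambda^{-1}\eta^{1,0}+\eta^{0,1}\qquad\text{and}\qquad\eta^{1,0}+\lambda\eta^{0,1}.$$
The second is $\lambda$ times the first. Their classes for $\nabla_\lambda$ are nonzero by \eqref{homotopy}, and they are $H$-invariant. The centralizer of $\chi_\pm(\lambda,0)$ is $H$, since it contains $H$ and has the same dimension. By (L1) at that representation, the derivatives of $p\circ\chi_\pm$ in $\eta$ are injective. They are invertible because $\dim S=\dim N$.

By Proposition \ref{dominable}, $S$ is dominable at $p(\rho)$. As $\rho$ was arbitrary, Theorem \ref{oka} applies.
\end{proof}

Let $\Theta$ be the module of derivations of $\cc[\br]$ which preserve all the jump ideals. Its submodule of invariants $\Theta^G$ is finitely generated over $\cc[\br]^G$, say by $\xi_1,\dots,\xi_e$. Each $\xi\in\Theta^G$ induces a vector field $\bar\xi$ on $M$. We denote the Euler vector field of a cone by $\sE$.

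\begin{lemma}\label{fields}
Let $f$ be the slice of Theorem \ref{local}.
\begin{enumerate}
\item There is $\xi_0\in\Theta^G$ such that $\xi_0\circ f$ and $\sE f$ agree to first order at $0$.
\item The fields $\bar\xi_1,\dots,\bar\xi_e$ are tangent to every stratum and span its tangent spaces.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be an $H$-invariant vector field on $\bar C$ which preserves the resonance ideals. We show that $\xi\circ f$ agrees with $\nu f$ to first order for some $\xi\in\Theta^G$. Let $\bar C_1$ be the first infinitesimal neighborhood of $0$ in $\bar C$. The orbit of $\rho$ is closed, so $f$ defines a closed embedding $G\times^H\bar C_1\to\br$. Since $G$ is reductive, the restriction map
$$\Theta^G\to(\Theta\otimes\sO_{\bar C_1})^H$$
is surjective. By \eqref{chart} and flatness, $\nu$ defines an element of $\Theta\otimes\sO^{\mathrm{an}}_{\br,\rho}$. Restrict it to $\bar C_1$ and project to the $H$-invariants. The projection does not change the induced derivation $\cc[\br]\to\sO_{\bar C_1}$, which is already invariant. Any preimage $\xi$ is as required.

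Taking $\nu=\sE$ proves (1). Taking for $\nu$ the constant fields with values in $N$ shows that the span of the $\bar\xi_j$ at $p(\rho)$ contains the tangent space of the stratum. Conversely, the Betti numbers are constant on the trajectory of $\xi_j$ through $\rho$. So this trajectory consists locally of conjugates of points of $f(N)$, and $\bar\xi_j$ is tangent to the stratum. This applies at every semisimple representation, which proves (2).
\end{proof}

It follows that the trajectories of the fields $\bar\xi_j$, and of their time-dependent linear combinations, stay in one stratum. The local flows act transitively on each stratum. Hence the closure of a stratum is a union of strata, and $U_\rho$ is Zariski open. Also, the ideal $I_T\subset\cc[\br]^G$ of any closed union of strata $T$ is preserved by $\Theta^G$.

\section{Construction of the exponential map}

Let $q\colon H^1(X,\End L_\rho)\to\cc^l$ be given by homogeneous generators, of positive degree, of the ring of $H$-invariant polynomials. Put $B=q(\bar C)$, which is the reduction of $\bar C\git H$. Scaling induces an action $b\mapsto s\cdot b$ on $\cc^l$ with positive weights. The words cone, ray and homogeneous refer to this action.

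Let $\sA$ be the set of tuples $a=(a_1,\dots,a_e)$ of entire functions on $\cc^l$ such that $a_j(q(\eta))=O(|\eta|^2)$ at the origin. For $a\in\sA$ we consider the following equation for a map $F\colon\bar C\to\br$:
\begin{equation}\label{ode}
\sE F=\xi_0\circ F+\sum_{j=1}^e(a_j\circ q)\;\xi_j\circ F.
\end{equation}
It is an ordinary differential equation along each ray. Our aim is to choose $a$ so that its solution exists on all of $\bar C$.

\begin{lemma}\label{germ}
For each $a\in\sA$, equation \eqref{ode} has a unique germ of solution $F_a$ which agrees with $f$ to first order at $0$. This germ is a slice. Moreover:
\begin{enumerate}
\item For $\eta\in\bar C$, the germ of the curve $s\mapsto F_a(s\eta)$ depends only on the functions $a_j(q(s\eta))$ of $s$. Changing these functions by $O(s^{k+1})$ changes the curve by $O(s^k)$.
\item If $T$ is a closed union of strata, then the germ $F_a^{-1}(p^{-1}T)$ is independent of $a$.
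\end{enumerate}
\end{lemma}

\begin{proof}
We work in the chart \eqref{chart}, with coordinates $(v,x)$, and extend the $\xi_j$ to vector fields on the ambient vector space. The field $\xi_0$ vanishes at $\rho$, hence along the orbit $x=0$. Its linearization on the normal space to the orbit is the identity at $\rho$, hence everywhere, by invariance. So its $x$-component is $x+O(|x|^2)$. By Lemma \ref{fields}(1), its $v$-component is $O(|x|(|v|+|x|))$.

Substitute $F(s\eta)=(v(s),s\,y(s))$, and put $\Xi=\xi_0+\sum a_j(q(s\eta))\xi_j$. Then \eqref{ode} becomes
\begin{equation}\label{regular}
\frac{dv}{ds}=\frac{\Xi^v(v,sy)}{s},\qquad\frac{dy}{ds}=\frac{\Xi^x(v,sy)-sy}{s^2},\qquad(v,y)(0)=(0,\eta).
\end{equation}
By the estimates above, the right hand sides are holomorphic at $s=0$ and vanish to second order in $(v,y,\eta)$. So for small $\eta$ there is a unique solution on $|s|\leq1$. Put $F_a(\eta)=(v(1),y(1))$. Rescaling $s$ shows that $F_a(s\eta)=(v(s),s\,y(s))$. Thus $F_a$ solves \eqref{ode} and agrees with $f$ to first order. Uniqueness and (1) are clear from \eqref{regular}, and $H$-equivariance follows from uniqueness.

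If an ideal is preserved by all the $\xi_j$ and by the scaling of $x$, then it is preserved by the time-dependent field \eqref{regular}. Its generators therefore satisfy a linear differential equation along the solution, so $F_a$ and $f$ pull it back to the same ideal. This applies to the ideal of $\bar C$, so that $F_a$ does map $\bar C$ to $\br$, and to the resonance ideals. The map \eqref{chart} for $F_a$ is an isomorphism, because an endomorphism of a germ which is tangent to the identity is an automorphism. Hence $F_a$ is a slice.

For (2), repeat the construction in the chart of the slice $F_0$. By uniqueness this gives the same maps $F_a$. In this chart $\xi_0$ is exactly the Euler field in $x$. So the ideal generated by $I_T$ is preserved by scaling, and $F_a$ and $F_0$ pull it back to the same ideal.
\end{proof}

By (L1), $F_a$ induces an isomorphism of germs $\bar F_a\colon(B,0)\to(M,p(\rho))$. For $b\in B$ and small $s$, the curve $u(s)=\bar F_a(s\cdot b)$ solves
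\begin{equation}\label{base}
s\,\frac{du}{ds}=\bar\xi_0(u)+\sum_ja_j(s\cdot b)\,\bar\xi_j(u).
\end{equation}
Let $D_a\subset B$ be the set of those $b$ for which this solution continues to all $s\in(0,1]$. It is open, contains $0$, and is stable under scaling by $(0,1]$. The germ $\bar F_a$ extends holomorphically to $D_a$.

Solutions of \eqref{base} stay in one stratum. So the inverse image under $\bar F_a$ of a closed union of strata is the intersection of $D_a$ with an algebraic cone. By Lemma \ref{germ}(2), this cone does not depend on $a$. We obtain a partition of $B$ into locally closed algebraic cones $B_S$, indexed by the strata, such that
$$\bar F_a^{-1}(S)=B_S\cap D_a\qquad\text{for all }a\in\sA.$$
Since $\bar F_a$ is an isomorphism near $0$, the cone $B_S$ is nonempty exactly when $S\subset U_\rho$, and then $\dim B_S=\dim S$.

\begin{prop}\label{complete}
There is $a\in\sA$ such that $D_a=B$ and $\bar F_a(B)=U_\rho$.
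\end{prop}

\begin{proof}
Embed $M$ in an affine space and extend the $\bar\xi_j$ to polynomial vector fields. Fix a number $\Lambda$ larger than the norm of the derivative of $\bar\xi_0$ at $p(\rho)$, and an integer $k>\Lambda$. We prove the following statement by induction on $\dim Q$.

\smallskip
\emph{Let $B'$ and $Q$ be closed algebraic cones in $B$, with $0\in B'\subset D_a$. Then $a$ can be modified, without changing it on $B'$, so that $B'\cup Q\subset D_a$.}
\smallskip

By Lemma \ref{germ}(1), such a modification does not change $\bar F_a$ on $B'$. Adding the components of $Q$ one at a time, we may assume that $Q$ is irreducible and not contained in $B'$. Let $S$ be the stratum for which $Q\cap B_S$ is dense in $Q$. Choose a homogeneous polynomial $h$ of positive degree which vanishes on $B'\cup(Q\setminus B_S)$ but not on $Q$. Put $Q'=Q\cap\{h=0\}$. By induction we may assume that $B'\cup Q'\subset D_a$.

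\smallskip
\emph{Step 1: denominators.} Let $g_1,g_2,\dots$ be finitely many generators of the ideal of $\overline S\setminus S$. The variety $\overline S\cap\{g_i\neq0\}$ is smooth and affine, and the $\bar\xi_j$ generate its tangent bundle. Splitting this surjection and clearing denominators, we find an integer $c_0\geq1$ and polynomial $1$-forms $\sigma_{ij}$ such that
\begin{equation}\label{inverse}
g_i^{c_0}\,\tau=\sum_{j=1}^e\sigma_{ij}(\tau)\,\bar\xi_j\qquad\text{for every vector $\tau$ tangent to $S$.}
\end{equation}
By the Nullstellensatz, some power of $h$ lies in the ideal generated by the $g_i\circ\bar F_a$ in $\sO_{Q,0}$. These generators satisfy a linear differential equation along the rays, and $h$ is homogeneous. So the same power of $h$ lies in this ideal at every point of $Q\cap D_a$. Hence there is an integer $c$ such that $h^c$ lies in the ideal sheaf generated by the $g_i^{c_0}\circ\bar F_a$ on $Q\cap D_a$. Put $m=c+k+1$.

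\smallskip
\emph{Step 2: a holomorphic map on $Q$.} By a partition of unity, there is a continuous function $\vartheta\colon Q\to(0,1]$, equal to $1$ near $Q'$, with $\vartheta(b)\cdot b\in D_a$ for all $b$. The map $b\mapsto\bar F_a(\vartheta(b)\cdot b)$ from $Q$ to $\overline S$ is continuous, is holomorphic near $Q'$, and sends $Q\setminus Q'$ to $S$. By Theorems \ref{strata} and \ref{forst}, there is a holomorphic map $\Phi\colon Q\to\overline S$ with
$$\Phi(Q\setminus Q')\subset S,\qquad\Phi\equiv\bar F_a\pmod{h^m}\ \text{ near }Q'.$$
If $\dim Q=\dim S$, we choose $\Phi$ with $\Phi(Q\setminus Q')=S$, using Remark \ref{onto}.

\smallskip
\emph{Step 3: new coefficients.} Since $\sE h$ is a multiple of $h$, we have
$$\sE\Phi-\bar\xi_0\circ\Phi-\sum_ja_j\,\bar\xi_j\circ\Phi=h^m\tau$$
for a holomorphic vector valued function $\tau$ on $Q$. On $Q\setminus Q'$ its values are tangent to $S$. Since $m>c$, the function $h^c$ lies in the ideal sheaf generated by the $g_i^{c_0}\circ\Phi$ near $Q'$. Away from $Q'$ this is the unit ideal. By Cartan's Theorem B, we can write $h^c=\sum_i\alpha_i\,(g_i^{c_0}\circ\Phi)$ with $\alpha_i$ holomorphic on $Q$.

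Extend the functions $\sum_i\alpha_i\,\sigma_{ij}(\tau)$ from $Q$ to entire functions $u_j$ on $\cc^l$, and put
$$a'_j=a_j+h^{k+1}u_j.$$
Then $a'\in\sA$, and $a'=a$ on $B'$. By \eqref{inverse} we have $\sum_j(a_j'-a_j)\,\bar\xi_j\circ\Phi=h^m\tau$. So for each $b\in Q$, the curve $\Phi(s\cdot b)$ solves \eqref{base} with coefficients $a'$.

It remains to identify this solution with $\bar F_{a'}(s\cdot b)$. Let $\Delta(s)$ be the distance between them. Both differ from $\bar F_a(s\cdot b)$ by $O(s^k)$, by Step 2 and Lemma \ref{germ}(1). So $s^{-\Lambda}\Delta(s)\to0$ as $s\to0$. On the other hand, for small $s$ the right hand side of \eqref{base} has Lipschitz constant at most $\Lambda$ near $p(\rho)$, so $s^{-\Lambda}\Delta(s)$ is nonincreasing. Hence $\Delta=0$. Thus $Q\subset D_{a'}$ and $\bar F_{a'}=\Phi$ on $Q$, which completes the induction.

\smallskip
Now take $B'=\{0\}$ and $Q=B$. This gives $D_a=B$ after finitely many modifications, and the sets $Q\setminus Q'$ which occur in them cover $B\setminus\{0\}$. If $S\subset U_\rho$ has positive dimension, one of these sets lies in $B_S$ and has dimension $\dim S$. By Step 2 it is mapped onto $S$, and the later modifications do not change the map on it. The only possible stratum of dimension zero in $U_\rho$ is $\{p(\rho)\}$. Hence $\bar F_a(B)=U_\rho$.
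\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $a$ as in Proposition \ref{complete}. For $b\in B$ consider the equation
\begin{equation}\label{upstairs}
s\,\frac{dr}{ds}=\xi_0(r)+\sum_ja_j(s\cdot b)\,\xi_j(r)
\end{equation}
on $\br$, for $s>0$. We claim that a solution exists as long as its image in $M$ does. The $G$-equivariant regular maps $\br\to\mathfrak{gl}(n,\cc)$ form a finitely generated $\cc[\br]^G$-module, on which the $\xi_j$ act. Choose generators which include the maps $r\mapsto r(\gamma)^{\pm1}$, for $\gamma$ in a finite generating set of $\pi_1(X)$. Along a solution they satisfy a linear differential equation, whose coefficients depend only on $s$ and on the image in $M$. So they stay bounded, which proves the claim.

We can therefore continue $F_a$ along all rays. Explicitly, embed $\br$ in an affine space, extend the $\xi_j$ to it, and fix $\eta_0\in\bar C$ and a small $s_0>0$. For $\eta$ near $\eta_0$, let $F(\eta)$ be the value at $s=1$ of the solution of \eqref{upstairs} with $b=q(\eta)$ and $r(s_0)=F_a(s_0\eta)$. The ideal of $\br$ and the jump ideals are preserved by the $\xi_j$. So the values of their generators at $F(\eta)$ and at $F_a(s_0\eta)$ differ by an invertible holomorphic matrix. Since $F_a$ is a slice and the resonance ideals are homogeneous, we obtain a holomorphic map of complex spaces $F\colon\bar C\to\br$ which pulls back the jump ideals to the resonance ideals everywhere. It is $H$-equivariant, and $p\circ F=\bar F_a\circ q$.

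Next we show that every $\rho'\in p^{-1}(U_\rho)$ is conjugate to a value of $F$. Write $p(\rho')=\bar F_a(b)$, and solve \eqref{upstairs} with $r(1)=\rho'$. Then $p(r(s))=\bar F_a(s\cdot b)$, so the solution exists on $(0,1]$. For small $s$, (L2) shows that $r(s)$ is conjugate to $F(\eta)$ for some small $\eta$, and (L1) shows that $q(\eta)=s\cdot b$. Equation \eqref{upstairs} is invariant under conjugation, so $\rho'$ is conjugate to $F(\eta/s)$.

The homogeneous affine variety $G/H$ is an Oka manifold. By Theorem \ref{forst} and Remark \ref{onto}, there is a surjective holomorphic map $\fm\to G/H$ which agrees with $v\mapsto e^vH$ to first order at $0$. By Grauert's Oka principle it lifts to a holomorphic map $\gamma\colon\fm\to G$ with $\gamma(0)=1$. Identify $\fm\times\bar C$ with $C$ by the differential of \eqref{chart}, and put
$$\Exp(v,\eta)=\gamma(v)\,F(\eta)\,\gamma(v)^{-1}.$$
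This map agrees with \eqref{chart} to first order, which gives (1). The jump ideals are invariant under conjugation, which gives (2). Since $G=\gamma(\fm)H$ and $F$ is $H$-equivariant, the image of $\Exp$ consists of all conjugates of values of $F$, which gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cover}]
The Zariski open sets $U_\rho$ cover $M$, so finitely many of them do.
\end{proof}

\section{Applications and questions}

The Goldman--Millson theorem restricts the singularities of the representation varieties of a K\"ahler group. Our results add a restriction which is meaningful even for smooth components.

\begin{cor}
Let $\Gamma$ be the fundamental group of a compact K\"ahler manifold, and let $Y$ be an irreducible component, of dimension $d$, of its reduced $GL(n,\cc)$ character variety. Then $Y$ has a dense Zariski open subset which is an Oka manifold and is the image of a holomorphic map from $\cc^d$.
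\end{cor}

\begin{proof}
The strata are irreducible and finite in number, so $Y$ is the closure of one of them. Apply Theorem \ref{strata} and Remark \ref{onto}.
\end{proof}

Three examples in rank one show the limits of Theorem \ref{main}. First, $\Exp$ cannot be algebraic in general, since a morphism from an affine space to a torus is constant. Second, its image need not be a whole connected component of $\br$. If $X$ is a curve of positive genus and $\rho$ is a nontrivial character, then (2) forces $\Exp$ to omit the trivial character.

Third, compactness cannot be dropped, even when the local theorem holds. The manifold $X=\cc^*$ is formal. At the trivial character we have $\br=\cc^*$, $C=\cc$, $\sV^1_1=\{1\}$ and $\sR^1_1=\{0\}$. By Picard's theorem, no entire function without zeros takes the value $1$ exactly once. So Theorem \ref{main}, unlike its local version, is not a consequence of formality alone.

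Budur and Wang \cite{BW} also treat the jump loci of $L_\rho\otimes W$ for a fixed semisimple local system $W$. If $W$ underlies a polarized complex variation of Hodge structure, then its connections $\nabla_\lambda$ are all isomorphic. We may then add the ideals of these loci to the jump ideals throughout, and the proof of Theorem \ref{main} is unchanged. For a general semisimple $W$ the twistor line moves $W$, and our argument does not apply. We do not know whether the theorem holds in that case. We also do not know whether $\Exp$ can be chosen to be a local isomorphism at every point of $C$.

\end{document}
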